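\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\bdd}{\partial}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[A converse to Fox reimbedding]{Incompressible surfaces,
handlebody fillings, and a converse to Fox reimbedding in non-Haken
$3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The standard source of non-Haken $3$-manifolds is Hatcher's theorem
that almost every Dehn filling of a small knot manifold is non-Haken.
We prove a version of this theorem for boundary of any genus. Each
closed orientable surface carries a fixed sequence of curves such that
regluing any $3$-manifold along the surface, by almost any product of
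twists about these curves, prevents incompressible surfaces of every
genus from crossing it. It follows that every small $3$-manifold with
boundary is a handlebody complement in infinitely many non-Haken
manifolds. We show also that any finite configuration of disjoint
surfaces of genus at least two is the complete list of incompressible
surfaces in some closed hyperbolic $3$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

A closed connected orientable surface in a $3$-manifold is {\em
essential} if it is a sphere bounding no ball, or has positive genus
and is incompressible and not $\bdd$-parallel. A manifold with no such
surface is {\em small}, and a closed small manifold is {\em
non-Haken}. Extending a theorem of Fox (\cite{F}), Scharlemann and
Thompson showed in \cite{ST} that a connected $3$-submanifold of a
non-Haken manifold $N$ is homeomorphic to the complement of
handlebodies in $N$ or in $S^3$. We take up the converse question:
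when can a given manifold $M$ be filled with handlebodies so that the
result is non-Haken? One expects an essential surface in $M$ to
survive most fillings, so the natural hypothesis is that $M$ is small.
We show that this hypothesis always suffices.

In Section 2 we construct on each surface a finite sequence of curves,
called a wall, which detects whether an action of the surface group on
a tree is trivial, and does so however the curves are twisted about
one another. In Section 3 we prove a form of Hatcher's theorem on
boundary slopes. Neither of these sections uses the other. They are
put together in Section 4 to show that {\em any} handlebody filling of
{\em any} small manifold becomes non-Haken once the gluing is changed
by almost any product of twists along a wall (Theorem
\ref{theorem:filling} and Corollary \ref{cor:converse}). In Section 5
the same twists are applied to incompressible surfaces, where they
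allow us to prescribe the entire set of incompressible surfaces in a
closed hyperbolic manifold (Theorem \ref{theorem:prescribe}).

Throughout, $3$-manifolds other than covering spaces are compact,
connected and oriented, and have no sphere boundary components.

\section{Walls in surfaces}

Trees will be simplicial, and groups will act on them without
inverting edges. Given such an action, a subgroup $A$ is {\em
elliptic} if it fixes a vertex; its fixed set $\Fix(A)$ is then a
subtree. The action is {\em trivial} if the whole group is elliptic.
When the group is $\pi_1(X)$, a connected subspace of $X$ is called
elliptic if the image of its fundamental group is. This does not
depend on base points.

\begin{lemma} \label{lemma:tree}
Suppose a group acts on a tree.
\begin{enumerate}
\item If any two of the subgroups $A, B, C$ generate an elliptic
subgroup, then $\langle A, B, C \rangle$ is elliptic.
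\item If $x$, $y$ and $xy$ are elliptic, then so is $\langle x, y
\rangle$.
\item If $y$ and $\langle x, yxy^{-1} \rangle$ are elliptic, then so
is $\langle x, y \rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements are in Serre's book (\cite[I.6.5]{Se}); the
first says that three pairwise intersecting subtrees have a common
vertex. For the third, suppose $\Fix(x)$ and $\Fix(y)$ are disjoint.
Let $q$ be the vertex of $\Fix(y)$ nearest to $\Fix(x)$, and let $e$
be the first edge on the path from $q$ to $\Fix(x)$. Then $e$ and $ye$
are different edges at $q$. Hence $\Fix(x)$ and $y\Fix(x) =
\Fix(yxy^{-1})$ lie in different components of the complement of $q$,
contrary to hypothesis.
\end{proof}

\begin{defin}
Let $c_1, \ldots, c_k$ be simple closed curves in the interior of a
compact connected orientable surface $P$, and let $\tau_j$ be the Dehn
twist about $c_j$. Integers $n_1, \ldots, n_k$ determine {\em twisted
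curves}
$$\gamma_j = \tau_1^{n_1} \cdots \tau_{j-1}^{n_{j-1}}(c_j), \qquad
1 \leq j \leq k.$$
The sequence $c_1, \ldots, c_k$ is a {\em wall} for $P$ if, for every
choice of the integers, every action of $\pi_1(P)$ on a tree in which
all the $\gamma_j$ are elliptic is trivial.
\end{defin}

The curves in a wall may intersect and may be repeated. Without the
twisting, a suitable set of curves is easily found from Lemma
\ref{lemma:tree}. The difficulty is that twisting destroys the
relations among the curves to which that lemma would be applied. We
avoid this by arranging that only two subsurfaces need to be compared
at a time, and that all the twisting between them preserves the first.

\begin{theorem} \label{theorem:wall}
Every compact connected orientable surface $P$ has a wall.
\end{theorem}

\begin{proof}
Let $P$ have genus $g$ and $r$ boundary components. We induct on
$3g + r$. For a sphere or a disk take the empty sequence, and for an
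annulus take the core. For a pair of pants take curves parallel to the
three boundary components. Twisting does not move these, so they form
a wall by Lemma \ref{lemma:tree}(2).

In the remaining cases we will choose two connected subsurfaces $P',
P'' \subset P$ to which the inductive hypothesis applies, and list a
wall for $P'$ followed by a wall for $P''$.

\bigskip

{\bf Claim} Suppose that for some choice of integers all the twisted
curves of this list are elliptic in an action $\rho$ of $\pi_1(P)$.
Then there is a homeomorphism $\phi$ of $P$, fixing $\bdd P$, such
that both $P'$ and $P''$ are elliptic in the action $\rho \circ
\phi_*$.

{\bf Proof of claim:} Let $\phi$ be the product of the twists
$\tau_j^{n_j}$ belonging to the first part of the list. The twisted
curves of the first part are twisted curves of the wall for $P'$, so
$P'$ is elliptic in $\rho$. Since $\phi$ is supported in $P'$, we have
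$\phi(P') = P'$, and $P'$ is elliptic in $\rho \circ \phi_*$ as well.
The twisted curves of the second part are the images under $\phi$ of
twisted curves of the wall for $P''$. So the latter curves, and with
them $P''$, are elliptic in $\rho \circ \phi_*$. This proves the
claim.

\bigskip

The action $\rho$ is trivial if and only if $\rho \circ \phi_*$ is. We
may therefore assume in what follows that $P'$ and $P''$ are both
elliptic.

\bigskip

{\bf Case 1.} $g \geq 1$.

Write $P = P_0 \cup Q$, where $P_0$ is a once-punctured torus in the
interior of $P$ and $Q$ is the closure of its complement. Choose
curves $a, b \subset P_0$ that cross once, and let $P'$ and $P''$ be
the complements in $P$ of open annuli about $a$ and $b$ respectively.
With a base point on $\bdd P_0$, there are generators $x, y$ of
$\pi_1(P_0)$ for which $\bdd P_0$ is $xyx^{-1}y^{-1}$ and the pairs of
pants $P_0 \cap P'$ and $P_0 \cap P''$ carry the subgroups
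$$A = \langle x, yxy^{-1} \rangle, \qquad
B = \langle y, xyx^{-1} \rangle.$$
Let $C$ be the image of $\pi_1(Q)$. The groups $\langle A, C \rangle$
and $\langle B, C \rangle$ are carried by $P'$ and $P''$, so they are
elliptic. In particular $y$ and $A$ are elliptic, so $\langle A, B
\rangle = \langle x, y \rangle$ is elliptic by Lemma
\ref{lemma:tree}(3). Now Lemma \ref{lemma:tree}(1) shows that
$\pi_1(P) = \langle A, B, C \rangle$ is elliptic.

\bigskip

{\bf Case 2.} $g = 0$ and $r \geq 4$.

View $P$ as a disk with $r - 1$ holes in a row, and let $x_1, \ldots,
x_{r-1}$ be the standard loops about the holes. Let $P'$ be the part
of $P$ outside a curve enclosing the first two holes, and $P''$ the
part outside a curve enclosing the second and third. To the end of the
list add one more curve, parallel to the boundary of the second hole.
It is moved neither by the twisting nor by $\phi$, so we may assume
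that $x_2$ is elliptic too. Set
$$A = \langle x_1x_2, x_3 \rangle, \qquad
B = \langle x_1, x_2x_3 \rangle, \qquad
C = \langle x_1x_2x_3, x_4, \ldots, x_{r-1} \rangle.$$
Again $\langle A, C \rangle$ and $\langle B, C \rangle$ are carried by
$P'$ and $P''$, and are elliptic. Thus $x_1$, $x_2$, $x_3$, $x_1x_2$
and $x_2x_3$ are elliptic, and by Lemma \ref{lemma:tree}(2) so are
$\langle x_1, x_2 \rangle$ and $\langle x_2, x_3 \rangle$. Any two of
the elements $x_1x_2$, $x_2$, $x_3$ therefore generate an elliptic
group. By Lemma \ref{lemma:tree}(1), $\langle x_1, x_2, x_3 \rangle =
\langle A, B \rangle$ is elliptic. One more application of Lemma
\ref{lemma:tree}(1) shows that $\pi_1(P) = \langle A, B, C \rangle$ is
elliptic.
\end{proof}

For a closed surface of genus $g \geq 1$ the wall so constructed has
$2^g(2^{2g-1} - 1)$ curves.

\section{Dehn surgery and actions on trees}

In \cite{Ha} Hatcher showed that the boundaries of incompressible,
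$\bdd$-incompressible surfaces in a link exterior lie in finitely many
families, on each of which the intersection pairing vanishes. (See
\cite{Fl} for a version with boundary of higher genus.) The theorem of
this section rests on the same idea, with attention paid to signs. We
give a direct proof, which needs no irreducibility or
incompressibility hypothesis. The identity in Claim 1 below is a form
of the symplectic relation of Neumann and Zagier (\cite{NZ}).

\begin{defin}
For $\nn, \nn' \in \Z^k$ write $\nn < \nn'$ if $n_j < n'_j$ for every
$j$. A subset of $\Z^k$ is {\em sparse} if there is a bound on the
length of the chains $\nn < \nn' < \nn'' < \cdots$ that it contains. A
statement holds for {\em almost all} $\nn$ if it holds outside a
sparse set.
\end{defin}

A sparse set meets each line parallel to $(1, \ldots, 1)$ in a bounded
number of points. So it contains only finitely many of the vectors
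$(n, \ldots, n)$, and the proportion of the integer points of
$[-R,R]^k$ that it contains is $O(1/R)$.

Let $L$ be a framed link of $k$ components in the interior of a
$3$-manifold $Y$. Let $E$ be its exterior, so that $\bdd E$ consists
of $\bdd Y$ and tori $T_1, \ldots, T_k$. On $T_j$ let $\mu_j$ be the
meridian and $\lambda_j$ the framing curve, oriented so that $\mu_j
\cdot \lambda_j = 1$ in the boundary orientation. For $\nn \in \Z^k$
let $Y(\nn)$ be the result of filling each $T_j$ along $\mu_j + n_j
\lambda_j$. In $\pi_1(Y(\nn))$ we have $\mu_j = \lambda_j^{-n_j}$.

\begin{defin}
An action of the fundamental group of a $3$-manifold on a tree is {\em
$\bdd$-elliptic} if every boundary component of the manifold is
elliptic.
\end{defin}

\begin{theorem} \label{theorem:surgery}
For almost all $\nn$, the curves $\lambda_1, \ldots, \lambda_k$ are
elliptic in every $\bdd$-elliptic action of $\pi_1(Y(\nn))$ on a tree.
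\end{theorem}

\begin{proof}
Call $\nn$ {\em exceptional} if the conclusion fails. We will divide
the exceptional vectors into finitely many types, and show that two
vectors of the same type never satisfy $\nn < \nn'$.

Fix a triangulation of $E$. Given an exceptional $\nn$, choose a
$\bdd$-elliptic action of $\pi_1(Y(\nn))$ on a tree for which
$$J = \{ j : \lambda_j \mbox{ is not elliptic} \}$$
is non-empty, and regard it as an action of $\pi_1(E)$. For $j \in J$
the group $\pi_1(T_j)$ preserves the axis of $\lambda_j$. Identify
this axis with $\R$ so that $\lambda_j$ translates it by some $t_j >
0$; then $\mu_j$ translates it by $-n_jt_j$. All other components of
$\bdd E$ are elliptic.

Since $\pi_1(E)$ acts freely on the vertices of the universal cover
$\tilde{E}$, there is an equivariant map $f$ from these vertices to
the vertices of the tree with the following properties. On each lift
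of an elliptic component of $\bdd E$ it is constant, and it takes each
lift of $T_j$, $j \in J$, into the corresponding axis. For an edge $e$
of $E$, let $w(e)$ be the distance between the images of the ends of a
lift of $e$. Extend $w$ linearly to formal sums of edges.

A tetrahedron has three pairs of opposite edges. By the four-point
condition for distances in a tree, two of these pairs have the same
total weight $w$. The {\em type} of $\nn$ records:
\begin{enumerate}
\item the set $J$;
\item for each tetrahedron, a choice of two pairs of opposite edges of
equal total weight;
\item for each triangle of $T_j$, $j \in J$, an ordering of its
vertices in which the real-valued function $f$, on a lift of the
triangle, is non-decreasing.
\end{enumerate}
There are finitely many possible types.

Suppose $\nn$ and $\nn'$ have the same type, and write $f', w', t'_j$
for the data belonging to $\nn'$. For formal sums of edges $x, y$ set
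$$x \wedge y = w(x)w'(y) - w(y)w'(x).$$
For an oriented triangle $\sigma$ with edges $e_1, e_2, e_3$ in cyclic
order set
$$\Omega(\sigma) = e_1 \wedge e_2 + e_2 \wedge e_3 + e_3 \wedge e_1.$$
Reversing the orientation of $\sigma$ changes the sign of
$\Omega(\sigma)$.

\bigskip

{\bf Claim 1} The sum of $\Omega$ over the triangles of $\bdd E$ is
zero.

{\bf Proof of claim 1:} Interior triangles occur in two tetrahedra
with opposite orientations, so it suffices to show that the sum over
the boundary of a single tetrahedron is zero. Number its vertices $0,
1, 2, 3$, and let
$$A = e_{01} + e_{23}, \qquad B = e_{02} + e_{13}, \qquad
C = e_{03} + e_{12}.$$
The four faces, coherently oriented, have cyclically ordered edges
$$(e_{23}, e_{13}, e_{12}), \quad (e_{23}, e_{02}, e_{03}), \quad
(e_{01}, e_{13}, e_{03}), \quad (e_{01}, e_{02}, e_{12}).$$
The sum of $\Omega$ over them is therefore $A \wedge B + B \wedge C +
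C \wedge A$. Because the types agree, two of $A, B, C$ have both the
same weight $w$ and the same weight $w'$. So the sum vanishes, proving
the claim.

\bigskip

{\bf Claim 2} For $j \in J$, the sum of $\Omega$ over the triangles of
$T_j$ is $-2t_jt'_j(n'_j - n_j)$.

{\bf Proof of claim 2:} Extend $(f, f')$ linearly over triangles to a
map from the universal cover of $T_j$ to $\R^2$. Consider a triangle
$\sigma$ with vertices $v_0, v_1, v_2$ in the order recorded by the
type, and orient it by that order. Both $f$ and $f'$ are
non-decreasing along $v_0, v_1, v_2$. So if $a$ and $b$ are the edges
$v_0v_1$ and $v_1v_2$, the third edge has the same weights as $a + b$,
and
$$\Omega(\sigma) = a \wedge b + b \wedge (a+b) + (a+b) \wedge a
= -\, a \wedge b.$$
The edges $a$ and $b$ are mapped to the vectors $(w(a), w'(a))$ and
$(w(b), w'(b))$. Thus $\Omega(\sigma)$ is $-2$ times the signed area
of the image of $\sigma$, and this remains true if the orientation of
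$\sigma$ is reversed.

The map $(f,f')$ is equivariant, with $\mu_j$ and $\lambda_j$ acting
on $\R^2$ as the translations by $(-n_jt_j, -n'_jt'_j)$ and $(t_j,
t'_j)$. The signed area of the image of a fundamental domain is the
determinant of these two vectors, namely $t_jt'_j(n'_j - n_j)$. This
proves the claim.

\bigskip

On the remaining components of $\bdd E$ the weights are zero. The two
claims therefore give
$$\sum_{j \in J} t_jt'_j(n'_j - n_j) = 0.$$
As $J$ is non-empty and each $t_jt'_j$ is positive, $\nn < \nn'$ is
impossible. So no chain of exceptional vectors is longer than the
number of types.
\end{proof}

We will also use the fact that surgery can be done without disturbing
a given finite quotient.

\begin{lemma} \label{lemma:congruent}
Suppose $m$ divides every $n_j$. Then $\pi_1(Y(\nn))$ and $\pi_1(Y)$
have the same quotients of exponent dividing $m$. In particular
$H_1(Y(\nn); \Z/m) \cong H_1(Y; \Z/m)$.
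\end{lemma}

\begin{proof}
A homomorphism from $\pi_1(E)$ to a group of exponent dividing $m$
kills $\mu_j\lambda_j^{n_j}$ if and only if it kills $\mu_j$.
\end{proof}

\section{Small manifolds as complements of handlebodies}

By Hatcher's theorem, all but finitely many Dehn fillings of a small
manifold bounded by a torus are non-Haken. Classical examples come
from $2$-bridge knots (\cite{HT}) and punctured torus bundles
(\cite{CJR}, \cite{FH}). The work closest to ours is that of Agol
(\cite{A}), who obtained small manifolds of arbitrarily large Heegaard
genus by applying Hatcher's theorem to certain links lying in the
fibers of a surface bundle. We too will do surgery on curves lying in
successive levels of a product. Fillings along boundary of higher
genus were studied by Lackenby (\cite{La}), who gave conditions under
which they are irreducible and atoroidal. As far as we know, there has
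been no general method for making them non-Haken.

Let $S$ be a closed orientable surface, possibly disconnected and with
no sphere components, in the interior of a $3$-manifold $Y$. For each
component $S_0$ of $S$ choose a wall $c_1, \ldots, c_k$ and a collar
$S_0 \times [0, k+1]$, and form the curves $c_j \times \{ j \}$, each
framed by its level. Let $L$ be the framed link made up of these
curves for all the components. We say that the manifolds $Y(\nn)$ of
Section 3 are obtained by {\em twisting $Y$ along $S$}.

The surgery on $c_j \times \{ j \}$ amounts to cutting along $S_0
\times \{ j \}$ and regluing by $\tau_j^{n_j}$, with the appropriate
handedness for $\tau_j$. So the collar is still a product in $Y(\nn)$,
and $Y(\nn)$ is $Y$ cut along $S$ and reglued by $\tau_1^{n_1} \cdots
\tau_k^{n_k}$ on each component. Moreover, when $\lambda_j$ is pushed
down to $S_0 \times \{ 0 \}$ through the first $j-1$ reglued levels,
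it becomes the twisted curve $\gamma_j$.

\begin{theorem} \label{theorem:twist}
Let $Y(\nn)$ be obtained by twisting $Y$ along $S$. For almost all
$\nn$, each component of $S$ is elliptic in every $\bdd$-elliptic
action of $\pi_1(Y(\nn))$ on a tree.
\end{theorem}

\begin{proof}
Restrict the action to the fundamental group of a component of $S$. By
Theorem \ref{theorem:surgery} all the twisted curves of its wall are
elliptic, so the restricted action is trivial.
\end{proof}

The passage between actions and surfaces is standard.

\begin{lemma} \label{lemma:small}
A $3$-manifold $M$ is small if and only if every $\bdd$-elliptic
action of $\pi_1(M)$ on a tree is trivial.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.3.1]{CS}, a non-trivial action yields a
non-empty system of essential surfaces, which can be chosen disjoint
from any given collection of elliptic boundary components. If the
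action is $\bdd$-elliptic, these surfaces can thus be chosen closed,
and $M$ is not small.

Conversely, a closed essential surface $F$ gives an action on the tree
dual to its lifts in the universal cover. The action is
$\bdd$-elliptic since $F$ misses $\bdd M$. It is non-trivial unless
$F$ separates and $\pi_1(F)$ maps onto the fundamental group of one
side. If $M$ is reducible, take $F$ to be a sphere; such a side would
be a ball, by the Poincar\'e conjecture. If $M$ is irreducible, such a
side would be $F \times I$, by \cite[Theorem 10.2]{He}. In either case
$F$ would not be essential.
\end{proof}

In particular compression bodies, among which we count handlebodies,
are small, since the outer boundary $\bdd_+$ carries the fundamental
group.

\begin{theorem} \label{theorem:filling}
Let $M$ be a small $3$-manifold and $S$ a union of components of $\bdd
M$. Form $Y$ by attaching a compression body along its outer boundary
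to each component of $S$, in any way at all, and twist $Y$ along $S$.
Then $Y(\nn)$ is small for almost all $\nn$.

In particular, if $Y$ is any closed manifold obtained from $M$ by
attaching handlebodies, then $Y(\nn)$ is non-Haken for almost all
$\nn$.
\end{theorem}

\begin{proof}
Take $\nn$ as in Theorem \ref{theorem:twist}, and consider a
$\bdd$-elliptic action of $\pi_1(Y(\nn))$ on a tree. Each component of
$\bdd M$ lies either in $S$ or in $\bdd Y(\nn)$, so the induced action
of $\pi_1(M)$ is $\bdd$-elliptic. By Lemma \ref{lemma:small} it is
trivial. But $Y(\nn)$ is again the union of $M$ and compression bodies
attached along their outer boundaries, so $\pi_1(M)$ maps onto
$\pi_1(Y(\nn))$. Hence the original action is trivial, and Lemma
\ref{lemma:small} shows that $Y(\nn)$ is small.
\end{proof}

Note that the wall depends only on the surface. Thus on each closed
surface there is a single sequence of mapping classes $\omega_n =
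\tau_1^n \cdots \tau_k^n$ which serves for every small manifold with
that boundary and every gluing map $\phi$: the filling by $\phi
\omega_n$ is non-Haken for all but finitely many $n$. Since $\omega_n$
lies in any given finite-index subgroup of the mapping class group
when $n$ is sufficiently divisible, non-Haken gluings occur in every
coset of every such subgroup.

To recognize hyperbolic examples we use the following consequence of
Perelman's geometrization theorem (see \cite{MT}).

\begin{lemma} \label{lemma:hyperbolic}
Let $N$ be closed and irreducible, with no incompressible torus. If
$H_1(N; \Z/p)$ has dimension at least $3$ for some prime $p$, then $N$
is hyperbolic.
\end{lemma}

\begin{proof}
Otherwise $N$ is Seifert fibered over $S^2$ with at most three
exceptional fibers, and so has Heegaard genus at most $2$.
\end{proof}

\begin{cor} \label{cor:converse}
Let $M$ be a small $3$-manifold with non-empty boundary. Then $M$ is
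the complement of a union of handlebodies in infinitely many distinct
non-Haken manifolds. If some component of $\bdd M$ has genus at least
$3$, these can be taken to be hyperbolic.
\end{cor}

\begin{proof}
Let $S_0$ be a component of $\bdd M$ of largest genus $g$, and fill
the other components with handlebodies to get $M'$. Fix a prime $p$.
The kernel of $H_1(S_0; \Z/p) \to H_1(M'; \Z/p)$ is a Lagrangian
subspace, so the second group has dimension at least $g$. The mapping
class group of $S_0$ is transitive on Lagrangian subspaces. We can
therefore attach a handlebody to $S_0$ whose meridians lie in this
kernel, and obtain a closed manifold $Y$ with $\dim H_1(Y; \Z/p) \geq
g$.

Twist $Y$ along $\bdd M$, with every $n_j$ equal to the same large
multiple of $p$. By Theorem \ref{theorem:filling} the result $N_p$ is
non-Haken, and by Lemma \ref{lemma:congruent} we have $\dim H_1(N_p;
\Z/p) \geq g$. The first homology of a non-Haken manifold is finite,
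so infinitely many of the $N_p$ are distinct. If $g \geq 3$ they are
hyperbolic, by Lemma \ref{lemma:hyperbolic}.
\end{proof}

It follows that a manifold embeds in a non-Haken manifold as soon as
it embeds in any small manifold, whatever the boundary of the latter.
The hypothesis on $M$ in the corollary cannot simply be dropped, since
a closed non-separating surface in $M$ remains non-separating in every
filling. On the other hand a manifold that is not small, such as the
exterior of a satellite knot, may have special fillings that are
non-Haken, and we do not determine when this happens.

Theorem \ref{theorem:filling} also shows that small manifolds are
plentiful, with any boundary we like.

\begin{cor} \label{cor:plenty}
For any $3$-manifold $Y$ and any $m \geq 1$ there is a small manifold
$M$ with $\bdd M \cong \bdd Y$ such that $\pi_1(M)$ and $\pi_1(Y)$
have the same quotients of exponent dividing $m$.
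\end{cor}

\begin{proof}
Split $Y$ along a Heegaard surface of positive genus into a handlebody
and a compression body. The handlebody is small. Apply Theorem
\ref{theorem:filling} and Lemma \ref{lemma:congruent}, with every
$n_j$ equal to the same large multiple of $m$.
\end{proof}

\section{Prescribing the incompressible surfaces}

We now turn to gluings along incompressible surfaces. It is known that
a sufficiently complicated gluing is a barrier to incompressible
surfaces of {\em bounded} genus; see \cite{Li} and \cite{B}, and
\cite{Har} for the case of a Heegaard surface. The complexity needed
in these results grows with the genus to be excluded, so for any one
gluing they leave surfaces of large genus uncontrolled. Twisting along
a wall excludes all genera at once.

\begin{theorem} \label{theorem:barrier}
Let $S$ be a closed orientable incompressible surface in an
irreducible $3$-manifold $Y$, and twist $Y$ along $S$. For almost all
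$\nn$, every closed connected orientable incompressible surface in
$Y(\nn)$ can be isotoped off $S$.
\end{theorem}

\begin{proof}
Take $\nn$ as in Theorem \ref{theorem:twist} and write $X = Y(\nn)$.
The pieces into which $S$ cuts $X$ are the same as for $Y$, so $X$ is
irreducible and $S$ is incompressible in $X$. Isotope the given
surface $F$ to minimize $|F \cap S|$. Each curve of intersection is
then essential in both surfaces. The action of $\pi_1(X)$ on the tree
dual to the lifts of $F$ in $\tilde{X}$ is $\bdd$-elliptic, so each
component of $S$ is elliptic.

Suppose a component $S_0$ of $S$ meets $F$. Let $\tilde{S}_0$ be a
lift of $S_0$, and let $v$ be a vertex fixed by its stabilizer. The
lifts of $F$ cut $\tilde{S}_0$ into regions. Each region determines a
vertex of the tree, and adjacent regions determine adjacent vertices.
The regions fall into finitely many orbits under the stabilizer, so
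there is a region $R$ whose vertex $u$ is farthest from $v$. Every
region adjacent to $R$ must determine the neighbor of $u$ in the
direction of $v$. Hence all of $\bdd R$ lies on a single lift
$\tilde{F}$ of $F$, and this lift is preserved by the stabilizer of
$R$.

Let $X'$ be $X$ cut along $F$, and let $P \subset X'$ be the piece of
$S_0$ covered by $R$. Both $\tilde{F}$ and the piece of $\tilde{X}$
corresponding to $u$ are contractible, so $P$ can be homotoped in
$X'$, rel boundary, into a copy of $F$ in $\bdd X'$. An incompressible
surface with this property is $\bdd$-parallel (\cite[\S 5]{W}). So $P$
and a subsurface of $F$ cobound a product region. Pushing that
subsurface across the region and just past $P$ reduces $|F \cap S|$, a
contradiction.
\end{proof}

To apply this we need pieces that contribute no surfaces of their own.

\begin{lemma} \label{lemma:pieces}
Given integers $g_1, \ldots, g_r \geq 1$, where $r \geq 0$, there is a
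small manifold $M$, not a product, whose boundary is incompressible
and has components of genera $g_1, \ldots, g_r$, and for which the
kernel of $H^1(M; \Z/3) \to H^1(\bdd M; \Z/3)$ has dimension $3$.
\end{lemma}

\begin{proof}
Apply Corollary \ref{cor:plenty}, with $m = 3$, to the connected sum
of handlebodies of genera $g_1, \ldots, g_r$ and three copies of $S^2
\times S^1$. The resulting small manifold $M$ has $\dim H^1(M; \Z/3) =
3 + \sum g_i$. By duality the image in $H^1(\bdd M; \Z/3)$ has
dimension $\sum g_i$, so the kernel has dimension $3$. For a
compression body this kernel is zero. So $M$ is not a compression
body, and in particular is not a product.

Suppose a component of $\bdd M$ were compressible. Compress it
maximally to obtain a compression body $C \subset M$ whose inner
boundary is incompressible in $M$. As $M$ is small, each component of
the inner boundary is $\bdd$-parallel. The product region cannot
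contain $C$, because $\bdd_+ C$ is compressible. So $M$ is the union
of $C$ and collars, and is itself a compression body, a contradiction.
\end{proof}

\begin{theorem} \label{theorem:prescribe}
Let $\Gamma$ be a finite connected graph, possibly with loops and
multiple edges, in which each edge $e$ is labelled by an integer $g_e
\geq 2$. Then there is a closed hyperbolic $3$-manifold $N$ containing
disjoint connected orientable incompressible surfaces $S_e$ of genus
$g_e$, with dual graph $\Gamma$, such that every closed connected
orientable incompressible surface in $N$ is isotopic to exactly one of
the $S_e$.
\end{theorem}

\begin{proof}
For each vertex $v$ take a manifold $M_v$ from Lemma
\ref{lemma:pieces}, with a boundary component of genus $g_e$ for each
end of an edge $e$ at $v$. Glue these in the pattern of $\Gamma$ to
get a closed oriented manifold $Y$. It is irreducible, and the union
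$S$ of the gluing surfaces $S_e$ is incompressible. Let $N = Y(\nn)$
be as in Theorem \ref{theorem:barrier}. (If $\Gamma$ has no edges, let
$N = Y$.)

A closed connected orientable incompressible surface in $N$ can be
isotoped into some $M_v$. Since $M_v$ is small, the surface is
parallel to one of the $S_e$. If two of the $S_e$ were isotopic they
would cobound a product, and any $M_v$ inside that product would be a
product too (\cite[Corollary 5.5 and Proposition 3.1]{W}). So no two
are isotopic.

In particular $N$ contains no incompressible torus. A class in
$H^1(M_v; \Z/3)$ that vanishes on $\bdd M_v$ extends over $N$, so
$\dim H^1(N; \Z/3) \geq 3$. By Lemma \ref{lemma:hyperbolic}, $N$ is
hyperbolic.
\end{proof}

Taking a product for the only piece gives one more application.

\begin{cor}
For every $g \geq 2$ there is a closed hyperbolic $3$-manifold,
fibered over the circle with fiber of genus $g$, in which the fiber is
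up to isotopy the only closed connected orientable incompressible
surface.
\end{cor}

\begin{proof}
Let $S$ be a closed surface of genus $g$, and twist $S \times S^1$
along a fiber, with every $n_j$ equal to the same large multiple of
$3$. By Theorem \ref{theorem:barrier} any incompressible surface can
be isotoped into $S \times I$, where it is parallel to the fiber. By
Lemma \ref{lemma:congruent} the first homology with $\Z/3$
coefficients has dimension $2g + 1$, so Lemma \ref{lemma:hyperbolic}
applies.
\end{proof}

\end{document}
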